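\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ka}{\kappa}
\newcommand{\ve}{\varepsilon}
\newcommand{\T}{\mathcal T}
\newcommand{\HH}{\mathcal H}
\newcommand{\sech}{\operatorname{sech}}

\title[Uniform decay for KdV type equations]{Large solutions of KdV type equations: uniform decay up to the soliton region}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35Q53; Secondary 35B40}
\keywords{Generalized KdV equation, large data, decay, virial estimates, breathers}

\begin{document}

\begin{abstract}
We consider the equation $u_t+(u_{xx}+f(u))_x=0$, where $f(s)/s^2$ is nonincreasing and equals $1$ at the origin. This class contains KdV and nonintegrable models with solitons, such as $f(s)=s^2-s^5$. We prove that every $H^1$ solution tends to zero uniformly on the whole half-line $x\le o(t)$ as $t\to+\infty$. The limit holds along all times, and no smallness, weight or $L^1$ bound is assumed. The solution also decays in the local energy norm, and its asymptotic distributions of mass and energy on the left obey the Airy dispersion relation. For small solutions and an arbitrary smooth nonlinearity $s^2+O(s^3)$, decay holds in a sector $-Vt\le x\le o(t)$. In particular, the conjecture of Mu\~noz on decay in compact sets holds in both settings. The main new ingredient is a monotonicity formula of Tao's type which remains true in the presence of solitons.
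\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Description of the problem}
We study real-valued solutions of the generalized Korteweg--de Vries equation
\begin{equation}\label{gKdV}
u_t+(u_{xx}+f(u))_x=0,\qquad (t,x)\in\R\times\R,
\end{equation}
with a nonlinearity which is quadratic at the origin:
\begin{equation}\label{f}
f(s)=s^2m(s),\qquad m\in C^\infty(\R),\quad m(0)=1.
\end{equation}
For large solutions our only further hypothesis will be
\begin{equation}\label{H}
m'(s)\le 0\quad\text{for all } s\in\R .
\end{equation}
Since $m(s)=\int_0^1(1-\theta)f''(\theta s)\,d\theta$, this holds whenever $f'''\le0$. Some examples are
\begin{enumerate}
\item $f(s)=s^2$ (KdV) and $f(s)=s^2+\mu s^3$ with $\mu<0$ (Gardner), which are integrable;
\item $f(s)=s^2-s^5$, and any polynomial $s^2-\sum_{j\ge1}a_js^{2j+1}$ with $a_j\ge0$;
\item $f(s)=2(e^{-s}-1+s)$.
\end{enumerate}
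All equations \eqref{gKdV}--\eqref{f} have solitons $Q_c(x-ct)$ of every small speed $c>0$.

\medskip

Put $F(s):=\int_0^sf$. We use the standard Cauchy theory of Kenig, Ponce and Vega \cite{KPV} (see also \cite{MM} for general $f$). Equation \eqref{gKdV} is locally well-posed in $H^1$, with a time of existence depending only on the norm of the data. The flow is continuous in $H^1$, preserves higher Sobolev regularity, and conserves the mass $\int u^2$ and the energy $\int(\frac12u_x^2-F(u))$. The word \emph{solution} always refers to this flow. Under \eqref{H} one has $F(s)\le s^3/3$, so the Gagliardo--Nirenberg inequality shows that every solution is global and bounded in $H^1$.

\medskip

Linear waves of frequency $\xi$ travel with velocity $-3\xi^2\le0$, whereas solitons travel to the right. When there are no breathers, the soliton resolution conjecture therefore has two halves: the solution should split into solitons in the region $x\gtrsim t$, and it should disperse in the linearly dominated region $x\le o(t)$. This paper is about the second half.

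Scattering methods give decay of small localized solutions when the nonlinearity is at least cubic \cite{HN,GPR}. For a quadratic nonlinearity the linear decay estimates persist in general only for a finite time \cite{IKT}. For KdV itself, inverse scattering describes localized solutions in detail \cite{AS,ES,DVZ}, and a transform for general $L^2$ data has recently appeared \cite{IST}. These tools are not available for the nonintegrable equations, which are our concern here.

The first result independent of integrability is due to Mu\~noz \cite{M18} and Mu\~noz and Ponce \cite{MP}. They proved that a small solution which stays bounded in $L^1$ tends to zero in $H^1(|x|\lesssim t^{1/2}/\log t)$. They conjectured that decay in the energy space on compact sets holds without the $L^1$ bound. M\'endez, Mu\~noz, Poblete and Pozo \cite{MMPP} removed this bound and reached windows of width $t^{2/3-}$, but only along a sequence of times. Decay along all times was obtained in the far region $x\lesssim -t\log^{1+\ve}t$ by Freire, Linares, Mu\~noz and Ponce \cite{FLMP}. The survey \cite{Mrev} lists the passage from the lower limit to the limit as open, even for small data. None of these results covers the region $x\sim -t$, where the radiation is expected to be.

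\subsection{Main results}
Throughout the paper, $r(t)\ge0$ is any function such that
\[
r(t)/t\to0\quad\text{as } t\to+\infty .
\]
Statements for negative times follow from the symmetry $(t,x)\mapsto(-t,-x)$.

\begin{thm}[Uniform decay of large solutions]\label{TH1}
Assume \eqref{f} and \eqref{H}, and let $u$ be any $H^1$ solution of \eqref{gKdV}. Then
\begin{equation}\label{D1}
\lim_{t\to+\infty}\ \sup_{x\le r(t)}|u(t,x)|=0 .
\end{equation}
Moreover, for every $V>0$,
\begin{equation}\label{D2}
\lim_{t\to+\infty}\ \sup_{-Vt\le x_0\le r(t)}\|u(t)\|_{H^1(x_0-1,x_0+1)}=0,
\end{equation}
and
\begin{equation}\label{D3}
\lim_{t\to+\infty}\|u_x(t)\|_{L^2(|x|\le r(t))}=0 .
\end{equation}
In particular, $u(t)\to0$ in $H^1$ of every bounded interval.
\end{thm}

\begin{rem}[Optimality of the region]
Because of small solitons, $r(t)$ cannot be replaced by $\beta t$ for any fixed $\beta>0$. A soliton placed far to the left shows that there is no rate of decay depending only on the $H^1$ norm.
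\end{rem}

\begin{rem}[Breathers]
By \eqref{D1}, if $t_n\to+\infty$ and $\inf_n|u(t_n,x_n)|>0$, then $\liminf x_n/t_n>0$. Thus every coherent structure moves to the right with positive speed. In particular, a nonzero $H^1$ solution with $u(t+T,x)=u(t,x-vT)$ for some $T>0$ must have $v>0$. The nonexistence theorems of \cite{MP} concern the case $v=0$ in weighted spaces.
\end{rem}

\begin{rem}
Hypothesis \eqref{H} is needed only on an open interval containing the closure of the range of $u$, since $m$ can be modified elsewhere. Hence Theorem \ref{TH1} applies to all small solutions as soon as $f'''(0)<0$.
\end{rem}

The second result shows that the region $x<0$ is indeed governed by the linear dispersion relation: on the ray $x=vt$, the solution oscillates at the frequency given by $v=-3\xi^2$.

\begin{thm}[Structure of the radiation]\label{TH2}
Under the hypotheses of Theorem \ref{TH1}, for every $V>0$,
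\begin{equation}\label{Mor}
\int_1^\infty\!\!\int_{-Vt}^0\Big[\Big(u_{xx}-\frac{x}{3t}u\Big)^2+u^4\Big]\,dx\,\frac{dt}{t}<+\infty .
\end{equation}
Moreover, there is a finite positive measure $\nu$ on $(-\infty,0)$ such that, for all $\psi\in C_c^\infty(-\infty,0)$,
\begin{equation}\label{nu}
\lim_{t\to+\infty}\int\psi\Big(\frac xt\Big)u^2\,dx=\int\psi\,d\nu,\qquad
\lim_{t\to+\infty}\int\psi\Big(\frac xt\Big)u_x^2\,dx=\int\frac{|v|}{3}\psi(v)\,d\nu(v).
\end{equation}
\end{thm}

Without \eqref{H}, we still obtain decay of small solutions in a sector which opens linearly in time.

\begin{thm}[Arbitrary perturbations of KdV]\label{TH3}
Assume only \eqref{f}, and put $\ve_0:=10^{-4}$. Let $\mu>0$ be such that $|m(s)-1|\le\mu|s|$ for $|s|\le\ve_0/\mu$. Let $u$ be a solution on $[0,\infty)$, bounded in $H^1$, with $\sup_{t\ge0}\|u(t)\|_{L^\infty}<\ve_0/\mu$. Then \eqref{D3} holds, and \eqref{D2} holds with $V=\ve_0/\mu$.
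\end{thm}

Every sufficiently large $\mu$ satisfies the condition on $m$, and all small $H^1$ data then satisfy the conditions on $u$. So the conjecture of \cite{M18,MP} holds for every smooth nonlinearity \eqref{f}.

\begin{rem}[The Gardner equation]
Let $f(s)=s^2+\mu s^3$ with $\mu>0$. There are explicit breathers of velocity $\beta^2-3\alpha^2$ whenever $\alpha,\beta>0$ and $\alpha^2+\beta^2>2/(9\mu)$; see \cite{Alejo,MP}. Letting $\beta\to0$, one finds arbitrarily small breathers with any prescribed velocity below $-2/(3\mu)$. Therefore \eqref{H} is necessary and sufficient for \eqref{D1} within the Gardner family, and the opening of the sector in Theorem \ref{TH3} is optimal up to the value of $\ve_0$.
\end{rem}

\begin{rem}[What is not proved]
We do not describe the soliton region $x\gtrsim t$. On windows of growing width we obtain decay of $u$ in $L^\infty$ and of $u_x$ in $L^2$, but not of $u$ in $L^2$. The pure quartic nonlinearity does not satisfy \eqref{f} and is not covered.
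\end{rem}

Let us describe the proof. We do not use the weighted integral of $u$ on which \cite{M18,MP,MMPP} are based, since it is unbounded in the energy space. Instead, to each ray $x=-3\ka t$, $\ka\ge0$, we associate the conserved density
\begin{equation}\label{h}
h:=u_x^2-\ka u^2-2F(u).
\end{equation}
Up to second derivatives, its flux across the ray, from right to left, is
\begin{equation}\label{T}
\T:=3z^2+4zf(u)+f(u)^2-2\ka\big(uf(u)-2F(u)\big),\qquad z:=u_{xx}+\ka u .
\end{equation}
For the Airy equation this is a square. In our case the quadratic form in $(z,f)$ is indefinite, and the last term is cubic and has no sign. The main point, proved in Section \ref{S2}, is that $\T$ is nevertheless coercive after integration over any interval between two critical points of $u$. In Section \ref{S3} we deduce a virial estimate whose weight can be moved and dilated at a small cost. In Section \ref{S4} we use this freedom to reach any point near the ray, which gives decay along all times. The theorems are proved in Sections \ref{S5} and \ref{S6}.

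\medskip

The idea of comparing the fluxes of energy and mass is due to Tao \cite{Tao}. He showed that for defocusing powers the center of energy moves to the left faster than the center of mass. See \cite{KS,Dodson} for applications, and \cite{Foc1,Foc2} for recent interaction functionals in focusing scattering problems. The weighted mass identity goes back to Kato \cite{Kato}, and localized combinations of energy and mass were used by Martel and Merle in the soliton region \cite{MM}. The use of virial estimates to prove local decay, and of time-dependent scales in the weights, follows \cite{KMM,M18,MP}. Estimate \eqref{Mor} is analogous to Nakanishi's Morawetz estimate \cite{Nak} for defocusing equations.

\section{Positivity of the flux}\label{S2}

In this section $u$ is a function of $x$ alone, and \eqref{f}--\eqref{H} hold. For $0\le\theta\le1$ we have $sm(s)\le sm(\theta s)\le s$, and $F(s)=s^3\int_0^1\theta^2m(\theta s)\,d\theta$. Consequently,
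\begin{equation}\label{prop}
sm(s)\le s,\qquad f'(s)\le2sm(s),\qquad sf(s)\le 3F(s)\le s^3,\qquad f(s)\ge s^2\ \text{ if } s\le0 .
\end{equation}
We write $q:=u_x$, and $f,f',F$ for $f(u),f'(u),F(u)$.

\begin{prop}\label{P1}
Let $\ka\ge0$ and let $u\in W^{2,\infty}(\alpha,\beta)$, where $(\alpha,\beta)$ is bounded and $q(\alpha)=q(\beta)=0$. Then
\begin{equation}\label{key}
\int_\alpha^\beta\T\,dx\ \ge\ \frac1{200}\int_\alpha^\beta(z^2+f^2)\,dx .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. An algebraic identity.} For a locally Lipschitz function $b=b(u)$, set
\[
S:=-\tfrac23fq-bq^3,\qquad \zeta:=z+\tfrac59f-\tfrac12bq^2 .
\]
Since $q_x=z-\ka u$,
\[
S_x=-\tfrac23f'q^2-b'q^4-\big(\tfrac23f+3bq^2\big)(z-\ka u).
\]
Adding \eqref{T} and completing the square in $z$, we obtain
\begin{equation}\label{id}
\T+S_x=3\zeta^2+\tfrac43\ka(3F-uf)+\tfrac2{27}f^2+\big(-b'-\tfrac34b^2\big)q^4+Wq^2,
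\end{equation}
where
\[
W:=3\ka ub+\tfrac53fb-\tfrac23f' .
\]
The second term on the right of \eqref{id} is nonnegative by \eqref{prop}. Put
\[
X:=3\zeta^2+\tfrac2{243}f^2+\tfrac1{162}b^2q^4 .
\]
The Cauchy--Schwarz inequality gives $z^2\le(\frac13+\frac{75}2+\frac{81}2)X$, and clearly $f^2\le\frac{243}2X$. Hence
\begin{equation}\label{X}
z^2+f^2\le200X .
\end{equation}

Almost everywhere on $\{q=0\}$ we have $q_x=0$. There \eqref{id} with $b=0$ gives $\T\ge X$. The set $\{q\ne0\}$ is a countable union of intervals at whose endpoints $q$ vanishes, and \eqref{key} is invariant under $x\mapsto-x$. So we may assume from now on that $q>0$ on $(\alpha,\beta)$.

\medskip

\emph{Step 2. Choice of $b$.} Define
\[
d:=\max\big\{\tfrac{27}{10}\ka,\,-u(\alpha)\big\},\qquad a:=2d-\tfrac{27}5\ka\in[0,2d].
\]
Then $u>-d$ on $(\alpha,\beta]$. We take the continuous function
\[
b(s):=\frac{6}{5(s+d)}\quad\text{if }-d<s\le2d,\qquad b(s):=\frac4{5s}\quad\text{if } s>2d .
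\]
Note that $0<b(s)\le\frac6{5(s+d)}$ for all $s>-d$. Also,
\[
q^2(x)=2\int_\alpha^xqq_x\le2\|q_x\|_{L^\infty}(u(x)+d).
\]
Thus $bq^2$ is bounded, all terms in \eqref{id} are bounded, and $S$ vanishes at both endpoints. In particular $\int_\alpha^\beta S_x=0$.

On the two ranges, $-b'$ equals $\frac56b^2$ and $\frac54b^2$ respectively. Hence $-b'-\frac34b^2\ge\frac1{12}b^2$, and \eqref{id} gives
\[
\T+S_x\ge X+\mathcal R,\qquad \mathcal R:=\tfrac{16}{243}f^2+\tfrac{25}{324}b^2q^4+Wq^2 .
\]
By \eqref{X}, it remains to prove that $\int_\alpha^\beta\mathcal R\ge0$.

Since $5ub\le4$, the first two inequalities in \eqref{prop} yield
\[
W\ge3\ka ub-\tfrac13(4-5ub)\,um(u)\ge3\ka ub-\tfrac13(4-5ub)\,u .
\]
Therefore
\begin{equation}\label{W}
W\ge\frac{2u(u-a)}{3(u+d)}\quad\text{if } u\le2d,\qquad W\ge0\quad\text{if } u>2d .
\end{equation}
So $\mathcal R$ can be negative only where $0<u<a$. If $a=0$ or $u(\beta)\le0$, the proof is finished.

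\medskip

\emph{Step 3. The case $a>0$ and $u(\beta)>0$.} Now $u(\alpha)=-d$, so $u$ crosses the whole interval $(-d,0)$. We show that the gain there compensates for the loss on $0<u<a$.

Where $-d<u<0$, write $s=-u$. Since $s\le d$ and $a\le2d$, we have $s+a\ge\frac{3a}{2d}s$. By \eqref{W} and $f^2\ge s^4$,
\[
\mathcal R\ge\frac{16}{243}s^4+\frac{as^2}{d(d-s)}q^2\ge\frac8{9\sqrt3}\sqrt{\frac ad}\,\frac{s^3}{\sqrt{d-s}}\,q .
\]
As $q\,dx=du$ and $\int_0^ds^3(d-s)^{-1/2}ds=\frac{32}{35}d^{7/2}$,
\begin{equation}\label{gain}
\int_{\{u<0\}}\mathcal R\,dx\ge\frac8{9\sqrt3}\cdot\frac{32}{35}\,a^{1/2}d^3 .
\end{equation}

Where $0<u<a$, we use the inequality $c_1q^3-c_2q\ge-\frac2{3\sqrt3}c_2^{3/2}c_1^{-1/2}$, valid for $c_1,c_2,q>0$. Together with $u+d\ge\frac32u$, it gives
\[
\begin{aligned}
\mathcal R&\ge\frac{q^4}{9(u+d)^2}-\frac{2u(a-u)}{3(u+d)}q^2\\
&\ge-\frac4{3\sqrt3}\Big(\frac{2u}{3(u+d)}\Big)^{1/2}u(a-u)^{3/2}q\ \ge\ -\frac8{9\sqrt3}\,u(a-u)^{3/2}q .
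\end{aligned}
\]
Hence
\begin{equation}\label{loss}
\int_{\{0<u<a\}}\mathcal R\,dx\ge-\frac8{9\sqrt3}\int_0^as(a-s)^{3/2}ds=-\frac8{9\sqrt3}\cdot\frac4{35}\,a^{7/2}.
\end{equation}
Since $a^3\le8d^3$, the sum of the right-hand sides of \eqref{gain} and \eqref{loss} is nonnegative.
\end{proof}

\section{Localization and the virial estimate}\label{S3}

We first insert a slowly varying weight in Proposition \ref{P1}. It will be essential that the error is of second order in the inverse of the scale. Below, $K\ge1$ is fixed, and constants may depend on $K$ and $f$.

\begin{lem}\label{L1}
Assume \eqref{f}--\eqref{H}. There are $\delta,C>0$ with the following property. Let $u\in H^3(\R)$ with $\|u\|_{H^1}\le K$, let $0\le\ka\le K$, and let $w(x):=\sech^2((x-x_0)/L)$ with $x_0\in\R$, $L\ge1$. Then
\begin{equation}\label{coer}
\int w\,\T\ \ge\ \delta\int w\,(z^2+u^4)-\frac C{L^2}.
\end{equation}
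If $f(s)=s^2$, one can take $\delta=1/400$.
\end{lem}

\begin{proof}
We have $\|u\|_{L^\infty}\le K$ and $|w'|\le2w/L$. After changing $m$ outside $[-K,K]$, we may assume that $m$ is bounded and still satisfies \eqref{H}.

\medskip

\emph{Step 1. Boundary terms.} At each point $x$, let $A\ge|u|$ be the unique solution of
\[
(A^2-u^2)(\ka+A)=q^2,
\]
and put $B:=A^3(\ka+A)^{1/2}$. We claim that, for every bounded interval,
\begin{equation}\label{bdry}
\int_\alpha^\beta\Big(\T-\frac{z^2+f^2}{200}\Big)\ge-C\big(B(\alpha)+B(\beta)\big).
\end{equation}
Indeed, if $q(\beta)\ne0$, continue $u|_{[\alpha,\beta]}$ to the right by the solution of $v''+(\ka+A)v=0$, $A=A(\beta)$, with the same value and derivative at $\beta$. Stop at the first zero of $v'$. The added piece has length at most $\pi(\ka+A)^{-1/2}$. On it $|v|\le A$ and $v''+\ka v=-Av$, so $|\T|\le CA^3(\ka+A)$. Its contribution to $\int\T$ is thus at most $CB(\beta)$. Proceed in the same way at $\alpha$, and apply Proposition \ref{P1} to the extended function. This proves \eqref{bdry}.

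Apply \eqref{bdry} to the intervals $\{w>s\}$ and integrate in $s\in(0,1)$. For any $\eta>0$ we get
\begin{equation}\label{cake}
\int w\Big(\T-\frac{z^2+f^2}{200}\Big)\ge-C\int|w'|B\ge-\eta\int wA^4-\frac{C}{\eta L^2}\int wA^2(\ka+A).
\end{equation}
At each point, either $A^2\le2u^2$ or $A^2(\ka+A)\le2q^2$. Consequently,
\begin{equation}\label{A}
A^2(\ka+A)\le2q^2+Cu^2,\qquad A^2\le2u^2+4P,\qquad P:=\frac{q^2}{\ka+|q|^{2/3}},
\end{equation}
with $P=0$ where $q=0$. In particular, the last integral in \eqref{cake} is at most $C$.

\medskip

\emph{Step 2. Estimate of $P$.} The function $\sigma(q):=q^3(\ka+|q|^{2/3})^{-2}$, with $\sigma(0)=0$, is of class $C^1$, and $0\le\sigma'\le3q^2(\ka+|q|^{2/3})^{-2}$. It follows that
\[
q\sigma=P^2,\qquad\ka\sigma'\le3P,\qquad\sigma'\le3P^{1/2},\qquad|\sigma|\le|q|P^{1/2}.
\]
An integration by parts gives
\[
\begin{aligned}
\int wP^2&=-\int wu\,\sigma'(q)(z-\ka u)-\int w'u\,\sigma(q)\\
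&\le\int w\Big(3|u||z|P^{1/2}+3u^2P+\frac2L|u||q|P^{1/2}\Big).
\end{aligned}
\]
By Young's inequality and \eqref{A},
\begin{equation}\label{A4}
\int wA^4\le C\int w(P^2+u^4)\le C\int w(z^2+u^4)+\frac C{L^2}.
\end{equation}

\medskip

\emph{Step 3. From $f^2$ to $u^4$.} Although $f$ may vanish at positive values, we have
\begin{equation}\label{u4}
\int wu^4\le C\int wf^2 .
\end{equation}
To see this, choose $s_0>0$ such that $m\ge\frac12$ on $(-\infty,2s_0]$. If $u(x)\le2s_0$, then $u^4\le4f^2$ at $x$. Suppose that $u(x)>2s_0$, and let $R:=K^2/s_0^2$. By the $L^2$ bound, $u$ cannot exceed $s_0$ on all of $[x,x+R]$. So there is a subinterval on which $u$ goes from $2s_0$ to $s_0$ and stays between these values. Its length is at least $s_0^2/K^2$, since $\|q\|_{L^2}\le K$, and on it $f\ge s_0^2/2$. In both cases,
\[
u^4(x)\le4f(u(x))^2+C\int_x^{x+R}f(u(x'))^2dx' .
\]
As $w(x)\le e^{2R}w(x')$ for $|x-x'|\le R$, this proves \eqref{u4}.

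Finally, combine \eqref{cake}, \eqref{A4} and \eqref{u4}, and take $\eta$ small. If $f(s)=s^2$, Step 3 is unnecessary and any $\delta<1/200$ is allowed.
\end{proof}

Estimate \eqref{coer} also holds for the nonlinearities of Theorem \ref{TH3}, provided that $\|u\|_{L^\infty}\le\ve_0/\mu$ and $3\ka\le\ve_0/\mu$. Indeed, let $\T_0$ be the expression \eqref{T} for the nonlinearity $s^2$. Since $|f-u^2|\le\mu|u|^3$ and $|F-u^3/3|\le\mu u^4/4$,
\[
|\T-\T_0|\le4\ve_0|z|u^2+3\ve_0u^4+3\ka\mu u^4\le6\ve_0(z^2+u^4).
\]
As $6\ve_0<1/800$, Lemma \ref{L1} applied to $\T_0$ gives \eqref{coer} with $\delta=1/800$.

\medskip

From now on, $u$ is a solution as in Theorem \ref{TH1} or Theorem \ref{TH3}. We call $\ka$ \emph{admissible} if $\ka\ge0$ in the first case, and if $0\le3\ka\le\ve_0/\mu$ in the second. We take $K$ strictly larger than $\ka$ and $\sup_{t\ge0}\|u(t)\|_{H^1}$. With $h$ as in \eqref{h}, define
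\[
\HH(t;y,L):=\int\tanh\Big(\frac{x+3\ka t-y}{L}\Big)\,h(t,x)\,dx .
\]
This functional is bounded uniformly in $t$, $y$ and $L$.

\begin{prop}\label{P2}
We have $u_{xx}\in L^2_{\rm loc}$ in space-time. Let $\ka$ be admissible, and let $y(t)$ and $L(t)\ge1$ be Lipschitz functions on $[t_1,t_2]\subset[0,\infty)$. Then
\begin{equation}\label{mono}
\begin{aligned}
&\Big[\HH(t;y(t),L(t))\Big]_{t_1}^{t_2}+\delta_1\int_{t_1}^{t_2}\frac1{L}\int_{|x+3\ka t-y|\le L}(z^2+u^4)\,dx\,dt\\
&\hspace{5cm}\le C\int_{t_1}^{t_2}\Big(\frac{\dot y^2+\dot L^2}{L}+\frac1{L^3}\Big)dt,
\end{aligned}
\end{equation}
where $\delta_1,C>0$ depend only on $K$ and $f$.
\end{prop}

\begin{proof}
Assume first that $u(0)\in H^\infty$, and put $g:=u_{xx}+f$. From $u_t=-g_x$ and $2u_xg=(u_x^2+2F)_x$ we obtain the local conservation laws
\begin{align}
(u_x^2-2F)_t&=(g^2+2u_{xx}g)_x-(u_x^2+2F)_{xxx},\notag\\
(u^2)_t&=(3u_x^2-2uf+2F)_x-(u^2)_{xxx}.\label{kato}
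\end{align}
Let $D:=\partial_t-3\ka\partial_x$. Using
\begin{equation}\label{hz}
h=-uz-2F+\tfrac12(u^2)_{xx},
\end{equation}
we can rewrite these laws as
\begin{align}
Dh&=\T_x-(u_x^2+2F+2\ka u^2)_{xxx},\label{Dh}\\
D(u^2)&=-(3uz+2uf-2F)_x+\tfrac12(u^2)_{xxx}.\label{Dm}
\end{align}

Set $\xi:=(x+3\ka t-y)/L$, $w:=\sech^2\xi$ and $\phi:=(\dot y+\dot L\xi)w$. Then $D\tanh\xi=-\phi/L$, and \eqref{Dh} gives
\[
\frac{d}{dt}\HH(t;y(t),L(t))=-\frac1L\int w\T-\frac1L\int\phi h+O(L^{-3}).
\]
We estimate the first term by \eqref{coer}. For the second we use \eqref{hz}, the bound $|F|\le C|u|^3$, and the boundedness of $(1+\xi^2)w$:
\[
\begin{aligned}
\Big|\int\phi h\Big|&\le C\int|\phi||u|(|z|+u^2)+\frac12\int|\phi_{xx}|u^2\\
&\le\frac\delta2\int w(z^2+u^4)+C\big(\dot y^2+\dot L^2+L^{-2}\big).
\end{aligned}
\]
Since $w\ge\sech^21$ for $|\xi|\le1$, integration in time yields \eqref{mono}.

A general solution is a limit in $C([0,t_2],H^1)$ of $H^\infty$ solutions, which eventually satisfy the same strict bounds on that time interval. Estimate \eqref{mono} bounds their second derivatives in $L^2_{\rm loc}$, and it passes to the limit by weak lower semicontinuity. Identities \eqref{kato} and \eqref{Dm} also pass to the limit in weak form.
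\end{proof}

\section{Decay along a ray}\label{S4}

Fix an admissible $\ka$. We call the integral on the right of \eqref{mono} the \emph{cost} of the path $(y,L)$. The path $y=0$, $L=\sqrt t$ has finite cost on $[1,\infty)$. Since $\HH$ is bounded, the limit
\begin{equation}\label{Hk}
H(\ka):=\lim_{t\to+\infty}\HH(t;0,\sqrt t)
\end{equation}
exists, and
\begin{equation}\label{ray}
\int_1^\infty\frac1{\sqrt t}\int_{|x+3\ka t|\le\sqrt t}(z^2+u^4)\,dx\,dt\le C .
\end{equation}
This is only a time average. To obtain information at a prescribed time, position and scale, we join them to the above path, both forward and backward in time.

\begin{lem}\label{L2}
There is a function $\eta(T)\ge0$, tending to $0$ as $T\to+\infty$, such that for all $T\ge8$, $y_0\in\R$ and $L_0\ge1$,
\begin{equation}\label{lim}
|\HH(T;y_0,L_0)-H(\ka)|\le C\mathcal E,\qquad \mathcal E:=\frac1{L_0}+\frac{|y_0|+L_0}{T}+\eta(T).
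\end{equation}
If in addition $L_0^2\le T/8$, then
\begin{equation}\label{box}
\int_T^{T+L_0^2}\!\!\int_{|x+3\ka t-y_0|\le L_0}(z^2+u^4)\,dx\,dt\le CL_0\,\mathcal E .
\end{equation}
\end{lem}

\begin{proof}
Let $\Lambda:=|y_0|+L_0+2\sqrt T$. We construct a path on $[T/2,3T/2]$ which equals $(y_0,L_0)$ at $t=T$ and $(0,\sqrt t)$ at the two endpoints. On each side of $T$ it consists of four stages of duration $T/8$, listed in order of increasing $|t-T|$:
\begin{enumerate}
\item $y=y_0$ and $L=(L_0^2+|t-T|)^{1/2}$;
\item $y=y_0$, and $L$ increases to $\Lambda$, with $\sqrt L$ affine in $t$;
\item $L=\Lambda$, and $y$ goes to $0$ at constant speed;
\item $y=0$, and $L$ decreases to its final value, with $\sqrt L$ affine in $t$.
\end{enumerate}
The first stage costs at most $\frac54\int_0^\infty(L_0^2+\tau)^{-3/2}d\tau=5/(2L_0)$. On each of the other stages, $\sqrt{T/8}\le L\le\Lambda$ and
\[
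\int\frac{\dot L^2}{L}=4\int\Big(\frac{d\sqrt L}{dt}\Big)^2\le\frac{32\Lambda}T,\qquad\int\frac{\dot y^2}L\le\frac{8\Lambda}T,\qquad\int\frac1{L^3}\le\frac C{\sqrt T}.
\]
Define
\[
\eta(T):=T^{-1/2}+\sup_{t\ge T/2}|\HH(t;0,\sqrt t)-H(\ka)| .
\]
The total cost is then at most $C\mathcal E$. Proposition \ref{P2} on $[T/2,T]$ gives $\HH(T;y_0,L_0)\le H(\ka)+C\mathcal E$. On $[T,3T/2]$ it gives
\[
H(\ka)+\delta_1\int_T^{3T/2}\frac1L\int_{|x+3\ka t-y|\le L}(z^2+u^4)\le\HH(T;y_0,L_0)+C\mathcal E .
\]
These two inequalities imply \eqref{lim}. They also imply \eqref{box}, because $y=y_0$ and $L_0\le L\le\sqrt2L_0$ on $[T,T+L_0^2]$.
\end{proof}

For fixed $L_0$, $y_0=o(T)$ and $T$ large, the right-hand side of \eqref{box} is bounded independently of $L_0$. We now show that this is incompatible with a bump of fixed height.

\begin{prop}\label{P3}
Let $t_n\to+\infty$ and $x_n/t_n\to-3\ka$, with $\ka$ admissible. Then
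\[
u(t_n,x_n)\to0\qquad\text{and}\qquad\|u(t_n)\|_{H^1(x_n-1,x_n+1)}\to0 .
\]
\end{prop}

\begin{proof}
Put $y_n:=x_n+3\ka t_n=o(t_n)$.

\emph{Step 1. Decay of $u$.} Suppose that $|u(t_n,x_n)|\ge\ve>0$ along a subsequence. Fix $L\ge1$, and set
\[
\mathcal D_n(t):=\int_{|x+3\ka t-y_n|\le L}(z^2+u^4)\,dx,\qquad M_n(t):=\int\chi\Big(\frac{x+3\ka t-y_n}L\Big)u^2\,dx .
\]
Here $\chi\in C_c^\infty(-1,1)$, $0\le\chi\le1$, and $\chi=1$ on $[-\frac12,\frac12]$. By \eqref{box} there is $C_*$, \emph{independent of $L$}, such that for all large $n$,
\begin{equation}\label{Cstar}
\int_{t_n}^{t_n+L^2}\mathcal D_n(t)\,dt\le C_* .
\end{equation}
The $H^1$ bound gives $|u(t_n,x)|\ge\ve/2$ for $|x-x_n|\le\ve^2/(4K^2)$. Hence $M_n(t_n)\ge\ve_1:=\ve^4/(8K^2)$. By \eqref{Dm} and the Cauchy--Schwarz inequality,
\[
|M_n'(t)|\le\frac CL\,\mathcal D_n(t)^{1/2}+\frac C{L^3}.
\]
For $t_n\le t\le t_n+L^{3/2}$, estimate \eqref{Cstar} therefore gives $|M_n(t)-M_n(t_n)|\le CL^{-1/4}$. If $L$ is large enough, then $M_n\ge\ve_1/2$ on this time interval. On the other hand, $M_n^2\le2L\,\mathcal D_n$, thanks to the term $u^4$. Thus
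\[
C_*\ge\int_{t_n}^{t_n+L^{3/2}}\mathcal D_n(t)\,dt\ge\frac{\ve_1^2}8L^{1/2},
\]
which is false for large $L$. This proves the first assertion.

\medskip

\emph{Step 2. Decay of $u_x$.} Let $\theta(\xi):=\tanh(\xi+1)-\tanh(\xi-1)$. Then $0<\theta\le Ce^{-2|\xi|}$, and $\theta\ge\tanh2$ on $[-1,1]$. With $\xi=(x+3\ka t-y)/L$,
\begin{equation}\label{diff}
\int\theta(\xi)u_x^2=\HH(t;y-L,L)-\HH(t;y+L,L)+\int\theta(\xi)(\ka u^2+2F).
\end{equation}
Take $t=t_n$, $y=y_n$ and $L\ge1$ fixed. By Step 1, applied to the sequences $x_n+x$, the bounded functions $u(t_n,x_n+\cdot)$ tend to zero pointwise. So the last integral tends to zero, and so does $\|u(t_n)\|_{L^2(x_n-1,x_n+1)}$. From \eqref{lim} we conclude that
\[
\limsup_{n\to\infty}\int_{|x-x_n|\le1}u_x^2(t_n,x)\,dx\le\frac CL .
\]
Since $L$ is arbitrary, the proof is complete.
\end{proof}

\section{End of proof of Theorems \ref{TH1} and \ref{TH3}}\label{S5}

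\noindent\emph{Proof of \eqref{D2}.} Let $t_n\to+\infty$ and $-Vt_n\le x_n\le r(t_n)$. Every subsequence has a further subsequence along which $x_n/t_n\to-3\ka$ with $0\le3\ka\le V$. In both theorems such a $\ka$ is admissible, so Proposition \ref{P3} applies.

\medskip

\noindent\emph{Proof of \eqref{D3}.} Use \eqref{diff} with $\ka=0$, $y=0$ and $L=r(t)+\sqrt t$. As $L\to\infty$ and $L=o(t)$, the difference of the two functionals tends to zero by \eqref{lim}. The remaining term is at most $C\sup_x\theta(x/L)|u(t,x)|$. On $|x|\le\sqrt{Lt}=o(t)$, the solution tends to zero uniformly by Proposition \ref{P3}. Outside this interval, $\theta(x/L)\le Ce^{-2\sqrt{t/L}}\to0$. This proves \eqref{D3}, and with it Theorem \ref{TH3}.

\medskip

\noindent\emph{Proof of \eqref{D1}.} In view of \eqref{D2}, it is enough to prove that $u(t_n,x_n)\to0$ when $t_n\to+\infty$ and $x_n/t_n\to-\infty$. Let $\varphi$ be smooth, with $0\le\varphi\le1$, $\varphi=1$ on $(-\infty,-1]$ and $\varphi=0$ on $[-\frac12,\infty)$. Testing \eqref{kato} against $\varphi(x/|x_n|)$, we find
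\[
\int_{x\le x_n}u^2(t_n,x)\,dx\le\int_{x\le x_n/2}u^2(0,x)\,dx+\frac{Ct_n}{|x_n|}\longrightarrow0 .
\]
Since $u^2(t_n,x_n)\le2K\|u(t_n)\|_{L^2(x\le x_n)}$, Theorem \ref{TH1} follows. \qed

\section{Proof of Theorem \ref{TH2}}\label{S6}

\noindent\emph{Proof of \eqref{Mor}.} The constant in \eqref{ray} is uniform for $0\le3\ka\le V+1$. On the domain of integration,
\[
\Big|z-\Big(u_{xx}-\frac x{3t}u\Big)\Big|\le\frac{|u|}{3\sqrt t}.
\]
So \eqref{ray} remains true with $z$ replaced by $u_{xx}-\frac x{3t}u$, which does not depend on $\ka$. We integrate this estimate over $0\le3\ka\le V+1$. For $t\ge1$ and $-Vt\le x\le0$, the set of such $\ka$ with $|x+3\ka t|\le\sqrt t$ has measure at least $1/(3\sqrt t)$. Fubini's theorem gives \eqref{Mor}.

\medskip

\noindent\emph{Proof of \eqref{nu}.} Let $\psi\in C_c^\infty(-\infty,0)$ and $\Psi(v):=\int_{-\infty}^v\psi$. Define
\[
N(t):=\int\Psi\Big(\frac xt\Big)u^2,\qquad J(t):=\int\psi\Big(\frac xt\Big)\Big(3u_x^2+\frac xtu^2\Big).
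\]
By \eqref{D1}, $\int|\psi(x/t)||u|^3\to0$. Hence \eqref{kato} gives
\begin{equation}\label{N}
tN'(t)=-J(t)+o(1).
\end{equation}
Next, by \eqref{Hk} with $\ka=-c/3$, the quantity
\[
\int\tanh\Big(\frac{x-ct}{\sqrt t}\Big)\big(3u_x^2+cu^2-6F\big)\,dx
\]
has a limit for every $c<0$, and it is uniformly bounded for $c$ in the support of $\psi$. We multiply it by $\frac12\psi'(c)$ and integrate in $c$. Uniformly in $v\in\R$,
\[
\begin{aligned}
\frac12\int\tanh\big(\sqrt t(v-c)\big)\psi'(c)\,dc&=\psi(v)+O(t^{-1/2}),\\
\frac12\int\tanh\big(\sqrt t(v-c)\big)\,c\,\psi'(c)\,dc&=v\psi(v)-\Psi(v)+\frac12\int\psi+O(t^{-1/2}).
\end{aligned}
\]
By dominated convergence and conservation of mass, $N(t)-J(t)$ has a finite limit $\ell$. Then \eqref{N} shows that $(tN)'\to\ell$. It follows that $N(t)\to\ell$ and $J(t)\to0$.

Every $\Psi\in C_c^\infty(-\infty,0)$ arises in this way. On such functions, $\Psi\mapsto\lim N(t)$ is a positive linear functional, bounded by $\|u(0)\|_{L^2}^2\|\Psi\|_{L^\infty}$. It is therefore given by a finite positive measure $\nu$, which proves the first limit in \eqref{nu}. The second follows from $J(t)\to0$ and the first limit applied to $v\psi(v)$. \qed

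\end{document}
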